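# Embedding subspaces of $L_p$ into $\ell_p^N$ for $p>2$: the accuracy exponent is $2$ or $3/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_p(d,\varepsilon)$ be the least $N$ such that every $d$-dimensional subspace of $L_p$ embeds into $\ell_p^N$ with accuracy $\varepsilon$. We determine it up to logarithmic factors for every fixed $p>2$. If $p$ is not an even integer and $d\gtrsim\log(1/\varepsilon)$, its order is $d^{p/2}\varepsilon^{-2}$. If $p\ge4$ is an even integer, its order for all $d$ and $\varepsilon$ is
$$\min\{d^{p/2}\varepsilon^{-3/2},\ d^{(p+1)/2}\varepsilon^{-1},\ d^p\}.$$
For even $p$, general linear embeddings are therefore polynomially better than coordinate sampling. The starting point is Dick's Gram-matrix argument for the inverse star discrepancy.

## 1. Introduction

Fix $p>2$. All spaces are real, and $c,C$ denote positive constants depending only on $p$.

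An *energy* on $\mathbb R^d$ is a function $F(x)=\int|\langle a,x\rangle|^p\,d\mu(a)$, where $\mu$ is a positive measure with finite $p$th moment. Energies are exactly the functions $\|Tx\|_p^p$ with $T:\mathbb R^d\to L_p$ linear. For $d\ge2$ and $0<\varepsilon\le1/2$, let $N_p(d,\varepsilon)$ be the least $N$ such that every energy admits vectors $b_1,\dots,b_N\in\mathbb R^d$ with
$$(1-\varepsilon)F(x)\le\sum_{j=1}^N|\langle b_j,x\rangle|^p\le(1+\varepsilon)F(x)\qquad(x\in\mathbb R^d).\tag{1}$$
Up to a constant factor in $\varepsilon$, this says that every subspace of $L_p$ of dimension at most $d$ embeds into $\ell_p^N$ with distortion $1+\varepsilon$. The dependence of $N_p$ on $\varepsilon$ is a long-standing problem; see [JS, p. 845] and [LWW, §1.2].

### Previous results

**Upper bounds.** The method of Bourgain, Lindenstrauss and Milman [BLM] gives
$$N_p(d,\varepsilon)\le Cd^{p/2}\varepsilon^{-2}\log^2d\,\log(d/\varepsilon);$$
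see [LT, Theorem 15.13]. Song and Zhang [SZ] reduce the logarithmic factor to at most $\log d$. Pellegrino and Teixeira [PT] obtain $C_{p,\sigma}d^{p/2}\varepsilon^{-2-\sigma}$ for every $\sigma>0$. For even $p$, the best previous bound is
$$C\min\{d^{p/2}\varepsilon^{-2},\ d^{(p+1)/2}\varepsilon^{-1},\ d^p\}.\tag{2}$$
Its three terms come from Schechtman [Sc], from [SZ], and from Carathéodory's theorem.

**Lower bounds for embeddings.** The bound $N_p\ge cd^{p/2}$ is classical [BDGJN]. For non-even $p$ and $d\gtrsim\log(1/\varepsilon)$, Li, Wang and Woodruff [LWW] proved the lower bound $\varepsilon^{-2}$ and Li [Li1] proved $d\varepsilon^{-2}$, both up to logarithms. Li's result settles $1\le p<2$. He states the lower bound $d^{p/2}\varepsilon^{-2}$ for non-even $p>2$ as an open problem. For fixed $d$ and non-even $p$, the order is $\varepsilon^{-2(d-1)/(d+2p)}$ [LLW, Li2].

**Lower bounds for sampling.** In the sampling problem, each $b_j$ must be a multiple of a point in the support of $\mu$. Under this restriction, Song and Zhang [SZ] proved that (2) is sharp for even $p\ge4$. They also proved that $d^{p/2}\varepsilon^{-2}$ is sharp up to logarithms for non-even $p>2$ and $d\gtrsim\log(1/\varepsilon)$. These results give no lower bound on $N_p$.

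### New results

**Theorem 1.** *Let $p>2$ not be an even integer. If $0<\varepsilon\le1/2$ and $d\ge6\log_2(1/\varepsilon)$, then*
$$N_p(d,\varepsilon)\ge\frac{c\,d^{p/2}}{\varepsilon^2\log^{(3p+1)/2}(1/\varepsilon)}.$$

**Theorem 2.** *Let $p\ge4$ be an even integer, $d\ge2$ and $0<\varepsilon\le1/2$. Put*
$$\mathcal M=\min\{d^{p/2}\varepsilon^{-3/2},\ d^{(p+1)/2}\varepsilon^{-1},\ d^p\}.$$
*Then*
$$c\,\mathcal M\log^{-11}d\ \le\ N_p(d,\varepsilon)\ \le\ C\,\mathcal M\log^3d.$$
*If $\varepsilon\ge(\log d)/d$, then $N_p(d,\varepsilon)\ge c\,d^{p/2}\varepsilon^{-3/2}$, with no logarithmic loss.*

Theorem 1 solves Li's problem. Theorem 2 shows that, for even $p$, embedding and sampling have different answers. At $\varepsilon=d^{-1/2}$, sampling needs order $d^{p/2+1}$ coordinates, while a linear embedding needs only $O(d^{p/2+3/4}\log^3d)$. We do not determine the optimal logarithmic factors.

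### Method and credit

Dick [D] transfers a uniform error bound to the Gram matrix $\Gamma$ of a family of tensor products. He then bounds the number of points by comparing $\operatorname{tr}\Gamma$ with $\operatorname{tr}\Gamma^2$; compare [W, Al]. Lemma 4 is a weighted form of that argument. Its transfer step uses the Hermite expansion of $|t|^p$, much as [BLM] uses spherical harmonics.

We apply Lemma 4 on many nearly orthogonal copies of a small Euclidean space. Tensoring with nearly orthogonal vectors is also used in [SZ] for sampling. Here we must also show that arbitrary vectors $b_j$ cannot be shared efficiently among the copies.

For even $p$ the Hermite expansion terminates, so this argument is unavailable. Our lower bound again transfers (1) to tensor products, but a counting argument replaces the rank bound. Our upper bound uses sparsification by partial colouring, as in [RR, SZ], inside a subspace, as in [BJM]. Its new step is to move some of the vectors to compensate for reweighting the others.

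## 2. Preliminaries

We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, and $\|\cdot\|$ for the operator norm. We put $\gamma_p=\mathbb E|g|^p$ for a standard Gaussian variable $g$.

For $T\in(\mathbb R^d)^{\otimes p}$, the injective norm is
$$\|T\|_\vee=\max_{|x_1|=\dots=|x_p|=1}|\langle T,x_1\otimes\dots\otimes x_p\rangle|.$$
Its dual is the projective norm $\|\cdot\|_\wedge$. Restricting the maximum to a product of $\frac1{2p}$-nets, of total size $e^{Cd}$, loses at most a factor $2$.

We use the following standard results.

**(T1) Matrix inequalities** [Tr, Theorems 4.1.1 and 5.1.1]. For symmetric $k\times k$ matrices $Z_i$ and independent uniform signs $\xi_i$,
$$\mathbb E\Big\|\sum\xi_iZ_i\Big\|\le\Big(2\log(2k)\Big\|\sum Z_i^2\Big\|\Big)^{1/2}.$$
If the $Z_i$ are independent random matrices with $0\preceq Z_i\preceq b\,\mathrm{Id}$ and $\|\sum\mathbb EZ_i\|\le\mu$, then $\mathbb P(\|\sum Z_i\|\ge t)\le k(e\mu/t)^{t/b}$.

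**(T2) Bennett's inequality.** If $X_i$ are independent and centred, $|X_i|\le b$, and $\sum\mathbb EX_i^2\le v$, then $\mathbb P(|\sum X_i|\ge t)\le2\big(ev/(bt)\big)^{t/b}$.

**(T3) The Maurey–Pisier inequality** [Pi, Theorem 2.2]. Let $Q$ be a polynomial map from a Euclidean space to a normed space, and let $g,g'$ be independent standard Gaussian vectors. Then $\mathbb E\|Q(g)-\mathbb EQ(g)\|\le\frac\pi2\mathbb E\|DQ(g)g'\|$.

**(T4) Partial colouring** [Ro, Lemma 9]. There are absolute constants $\delta,\delta'>0$ with the following property. Let $W\subseteq\mathbb R^k$ be a subspace of codimension at most $\delta k$. Every closed symmetric convex subset of $W$ of Gaussian measure at least $e^{-\delta k}$ contains a point of $[-1,1]^k$ with at least $\delta'k$ coordinates equal to $\pm1$.

**(T5) Chaining.** Let $\|y\|_*=\max_i|\langle u_i,y\rangle|$, where the $u_i$ are at most $2d^p$ vectors in the unit ball of $\mathbb R^d$. Let $(X_x)$ be a centred Gaussian process on a subset of that ball containing $0$. If $X_0=0$ and $\|X_x-X_{x'}\|_{L_2}\le A\|x-x'\|_*$, then
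$$\mathbb E\sup_x|X_x|\le CA\log^{3/2}(2d).$$
Indeed, by the dual Sudakov inequality and the volume bound, the metric entropy of the ball at scale $t\le1$ is at most $C\min\{t^{-2}\log(2d),\,d\log(3/t)\}$. Dudley's inequality then gives the claim; see [LT, Chapters 3 and 11].

Both lower bounds use the following vectors. Write $\tau=(\log D)/D$.

**Lemma 3.** *Given $0<\kappa<1$, there are $\theta\in(0,1)$ and $R\in\mathbb N$, depending only on $p$ and $\kappa$, with the following property. Let $n=\lfloor\theta D^{p/2}\rfloor$, and let $v_1,\dots,v_n$ be independent and uniform in $\{\pm D^{-1/2}\}^D$. With probability tending to $1$ as $D\to\infty$:*

*(a) For every $k$ and every $B\in\mathbb R^{D\times k}$, the sum of the numbers $|B^{\top}v_s|^p$, omitting the $R$ largest, is at most $\kappa|B|^p$.*

*(b) $\frac1n\sum_sv_sv_s^{\top}\preceq\frac CD\,\mathrm{Id}$.*

*(c) $|\langle v_s,v_t\rangle|\le C\sqrt\tau$ for $s\ne t$. Every subfamily of at most $s_0=\lfloor c/\tau\rfloor$ vectors has Gram matrix with spectrum in $[1/2,2]$.*

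*Proof.* A $D\times r$ matrix of independent signs has norm at most $C(\sqrt D+\sqrt r+t)$ with probability at least $1-2e^{-t^2}$ [V, Theorem 4.4.5]. Take $t^2=3r\log(en/r)$ and a union bound over all subsets. With probability $1-o(1)$, every $S\subseteq\{1,\dots,n\}$ of size $r\ge1$ satisfies
$$\Big\|\sum_{s\in S}v_sv_s^\top\Big\|\le C\Big(1+\frac{r\log(en/r)}D\Big).$$
Taking $r=n$ gives (b).

It also follows that the $r$th largest of the numbers $|B^\top v_s|^2$ is at most $C(1/r+\log(en/r)/D)|B|^2$. Raise this to the power $p/2$ and sum over $r>R$. Since $\sum_{r\le n}\log^{p/2}(en/r)\le Cn$, the result is at most $C(R^{1-p/2}+\theta)|B|^p$. This proves (a) for large $R$ and small $\theta$.

Part (c) consists of Hoeffding's inequality and the restricted isometry property of sign matrices [V, §10.5], since $\log n\le p\log D$. ∎

We use Lemma 3 only with $\kappa$ depending on $p$ alone.

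## 3. Proof of Theorem 1

In this section $p$ is not an even integer. Put $r=\lceil2\log_2(1/\varepsilon)\rceil$ and $k=2r$, so that $k\le d$.

**Lemma 4 (Gram estimate).** *Let $u_j\in\mathbb R^k$ be unit vectors and let $w_j\ge0$. Suppose $f(y)=\sum_jw_j|\langle u_j,y\rangle|^p$ is within a factor $1\pm\varepsilon$ of a positive multiple of $|y|^p$. Then*
$$\sum_jw_j^2\le C\varepsilon^2r^{p+1/2}\Big(\sum_jw_j\Big)^2.$$

*Proof.* Normalise so that $\sum w_j=1$. Let $f_0(y)=\mathbb E_u|\langle u,y\rangle|^p$, where $u$ is uniform on the sphere. This is a multiple of $|y|^p$ with the same Gaussian mean as $f$. Hence $|f-f_0|\le4\varepsilon f_0$, and in Gaussian $L_2$,
$$\|f-f_0\|_{L_2}\le4\varepsilon\gamma_{2p}^{1/2}.$$

Expand $|t|^p=\sum_{l\ge0}\alpha_lH_{2l}(t)$ in orthonormal Hermite polynomials. The coefficients are
$$\alpha_l=\gamma_p\frac{p(p-2)\cdots(p-2l+2)}{\sqrt{(2l)!}}.$$
None vanishes, and
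$$\frac{\alpha_{l+1}^2}{\alpha_l^2}=\frac{(2l-p)^2}{(2l+1)(2l+2)}=1-\frac{p+3/2}{l}+O(l^{-2}).$$
Therefore $\beta:=\sum_{l\ge r}\alpha_l^2\ge cr^{-p-1/2}$.

Let $\Pi$ be the orthogonal projection onto Hermite degrees at least $2r$. Let $\Gamma_l$ be the Gram matrix of the tensors $\sqrt{w_j}\,u_j^{\otimes l}$. For unit vectors $u,u'$ we have $\mathbb EH_{2l}(\langle u,y\rangle)H_{2l}(\langle u',y\rangle)=\langle u,u'\rangle^{2l}$. Thus
$$\|\Pi f\|_{L_2}^2=\sum_{l\ge r}\alpha_l^2\operatorname{tr}\Gamma_l^2\ge\beta\sum_jw_j^2.$$
In the same way, with $u,u'$ independent and uniform on the sphere,
$$\|\Pi f_0\|_{L_2}^2\le\beta\,\mathbb E\langle u,u'\rangle^{2r}=\beta\prod_{i=0}^{r-1}\frac{2i+1}{2r+2i}\le\beta2^{-r}\le\beta\varepsilon^2.$$
The triangle inequality gives $(\sum w_j^2)^{1/2}\le\varepsilon+C\varepsilon\beta^{-1/2}$. ∎

Now put $D=\lfloor d/k\rfloor$. Choose $n\ge cD^{p/2}$ unit vectors $v_s\in\mathbb R^D$ satisfying Lemma 3(a) with $\kappa=1/6$. If $D$ is too small for Lemma 3, a single vector will do. On $\mathbb R^{D\times k}$ define
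$$F(X)=\sum_{s=1}^n|X^\top v_s|^p=\gamma_p^{-1}\sum_{s=1}^n\mathbb E\,|\langle X,v_sg^\top\rangle|^p,$$
where $g$ is standard Gaussian in $\mathbb R^k$. This is an energy in dimension $Dk\le d$.

Suppose matrices $B_1,\dots,B_N$ satisfy (1). Put
$$w_{js}=|B_j^\top v_s|^p,\qquad A=\mathbb E|g|^p/\gamma_p.$$

First take $X=v_sy^\top$. Then
$$F(X)=|y|^p\sum_t|\langle v_s,v_t\rangle|^p,\qquad \langle B_j,X\rangle=\langle B_j^\top v_s,y\rangle.$$
The sum over $t$ lies in $[1,R+1]$. Averaging (1) over Gaussian $y$, and then applying Lemma 4, gives for every $s$
$$\frac A2\le\sum_jw_{js}\le CA,\qquad\sum_jw_{js}^2\le CA^2\varepsilon^2r^{p+1/2}.\tag{3}$$

Next average (1) over a standard Gaussian matrix $X$. This gives $\sum_j|B_j|^p\le\frac32nA$. By (3) and Lemma 3(a),
$$\frac{nA}2\le\sum_{j,s}w_{js}\le R\sum_j\max_sw_{js}+\frac16\sum_j|B_j|^p\le R\sum_j\max_sw_{js}+\frac{nA}4.$$
Cauchy–Schwarz and (3) now give
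$$\Big(\frac{nA}{4R}\Big)^2\le N\sum_{j,s}w_{js}^2\le CNnA^2\varepsilon^2r^{p+1/2}.$$
Hence $N\ge cn\varepsilon^{-2}r^{-p-1/2}$. Since $n\ge c(d/r)^{p/2}$, Theorem 1 follows. ∎

## 4. The upper bound in Theorem 2

From now on $p\ge4$ is even. Put $\ell=\log(2d)$.

**Proposition 5.** *Let $F=\sum_{i=1}^N\langle a_i,\cdot\rangle^p$ on $\mathbb R^d$, with $N\le d^p$ and $K:=Nd^{-p/2}\ge C\ell^3$. There is a sum $F'$ of at most $(1-c)N$ $p$th powers of linear forms such that*
$$|F'-F|\le C\min\{\ell^2K^{-2/3},\ \sqrt d\,K^{-1}\}\,F.$$

This implies the upper bound. By Carathéodory's theorem, every energy is a sum of at most $\binom{d+p-1}p\le d^p$ $p$th powers. Apply the proposition repeatedly while
$$K>C_1\ell^3\min\{\varepsilon^{-3/2},\ \sqrt d/\varepsilon\}.$$
The values of $K$ decrease geometrically, so the relative errors sum to at most $\varepsilon/2$ when $C_1$ is large. The final sum satisfies (1) and has at most $C\ell^3\mathcal M$ terms.

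*Proof of Proposition 5.*

**Step 1: normalisation.** Restrict to the span of the $a_i$. By Lewis's theorem [Le], after a linear change of variables, $\sum|a_i|^{p-2}a_ia_i^\top$ is a multiple of the identity. Scale so that $\sum|a_i|^p=N/2$. Jensen's inequality gives $F(x)\ge\frac K2|x|^p$. Thus the convex set
$$\Omega=\{x:F(x)\le K/2\}$$
lies in the unit ball. By homogeneity, an additive error $\Delta$ on $\Omega$ gives relative error at most $2\Delta/K$ everywhere.

At least $N/2$ indices satisfy $|a_i|\le1$. Call them *short*. All other terms of $F$ are left unchanged. Put $\|y\|_a=\max_{i\text{ short}}|\langle a_i,y\rangle|$.

**Step 2: splitting the short indices.** Put
$$\lambda=K^{2/3},\qquad\phi_i=a_i^{\otimes(p-1)},\qquad S_E=\sum_{i\in E}\phi_i\phi_i^\top,$$
and let $S$ be this sum over all short indices. The matrices
$$Z_i=(\lambda+S)^{-1/2}\phi_i\phi_i^\top(\lambda+S)^{-1/2}$$
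satisfy $\|\sum Z_i^2\|\le1/\lambda$. Since $\lambda\ge C\ell^2$, (T1) gives signs with $\|\sum\xi_iZ_i\|\le1/2$.

Let $I,J$ be the two sign classes, labelled so that $|J|\ge N/4$. Then $S_J-S_I\preceq\frac12(\lambda+S_I+S_J)$, so
$$S_J\preceq3M,\qquad M:=\lambda\,\mathrm{Id}+S_I.$$
For $i\in I$ and $j\in J$, define $P_{ij}=\phi_i^\top M^{-1}\phi_j$. From $S_I\preceq M$, $S_J\preceq3M$ and $M\succeq\lambda\,\mathrm{Id}$ we obtain
$$\|P\|\le\sqrt3,\qquad\sum_{j}P_{ij}^2\le\frac3\lambda,\qquad\sum_{i}P_{ij}^2\le\frac1\lambda.\tag{4}$$
For $j\in J$ define the residual
$$r_j(x)=\langle a_j,x\rangle^{p-1}-\sum_{i\in I}P_{ij}\langle a_i,x\rangle^{p-1}=\lambda\,\phi_j^\top M^{-1}x^{\otimes(p-1)}.$$
The same matrix inequalities give
$$\sum_{j\in J}r_j(x)^2\le3\lambda\qquad(|x|\le1).\tag{5}$$

**Step 3: the update.** For $\sigma\in\mathbb R^J$ and $i\in I$, put
$$h_i(\sigma)=\sum_{j\in J}P_{ij}\sigma_ja_j.$$
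Let $F_\sigma$ be obtained from $F$ by replacing its short terms by
$$\sum_{j\in J}(1+\sigma_j)\langle a_j,x\rangle^p+\sum_{i\in I}\langle a_i-h_i(\sigma),x\rangle^p.$$
The part of $F_\sigma-F$ that is linear in $\sigma$ is
$$\Lambda_\sigma(x)=\sum_{j\in J}\sigma_j\langle a_j,x\rangle^p-p\sum_{i\in I}\langle a_i,x\rangle^{p-1}\langle h_i(\sigma),x\rangle.$$
Define
$$Q_x(\sigma)=\sum_{i\in I}\langle h_i(\sigma),x\rangle^p,\qquad U(\sigma)=\sup_{x\in\Omega}Q_x(\sigma)^{1/p}.$$
The function $U$ is a seminorm. By the binomial theorem and Hölder's inequality,
$$|F_\sigma-F-\Lambda_\sigma|\le\sum_{t=2}^p\binom ptK^{1-t/p}U(\sigma)^t\quad\text{on }\Omega.\tag{6}$$

By (4), the linear map $\sigma\mapsto(h_i(\sigma))_{i\in I}$ has squared Hilbert–Schmidt norm at most $|J|/\lambda$. Removing its largest singular directions gives a subspace $W$ of codimension at most $\delta|J|$ on which
$$\sum_{i\in I}|h_i(\sigma)|^2\le\frac{|\sigma|^2}{\delta\lambda}.\tag{7}$$
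Let $g$ be a standard Gaussian vector in $W$. Its covariance in $\mathbb R^J$ is at most the identity.

**Step 4: the linear part.** Differentiating in $x$ in the direction $y$ gives
$$\partial_y\Lambda_g(x)=p\sum_{j\in J}g_jr_j(x)\langle a_j,y\rangle-p(p-1)\sum_{i\in I}\langle a_i,x\rangle^{p-2}\langle a_i,y\rangle\langle h_i(g),x\rangle.$$
Let $x\in\Omega$. By (5), the first sum has $L_2$ norm at most $\sqrt{3\lambda}\,\|y\|_a$.

Since $2p-4\ge p$ and $|\langle a_i,x\rangle|\le1$, we have $\sum_{i\in I}\langle a_i,x\rangle^{2p-4}\le K$. By (7), the second sum is therefore a linear functional on $W$ of norm at most $C\sqrt{K/\lambda}\,\|y\|_a$.

Both bounds are at most $CK^{1/3}\|y\|_a$. Integrate along segments in $\Omega$ and apply (T5):
$$\mathbb E\sup_\Omega|\Lambda_g|\le CK^{1/3}\ell^{3/2}.\tag{8}$$

**Step 5: the higher-order part.** For $x\in\Omega$, Hölder's inequality and (4) give
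$$\mathbb EQ_x(g)\le C\sum_i\Big(\sum_jP_{ij}^2\langle a_j,x\rangle^2\Big)^{p/2}\le C\lambda^{1-p/2}\sum_{i,j}P_{ij}^2\langle a_j,x\rangle^p\le CK\lambda^{-p/2}.$$
Let $g'$ be an independent copy of $g$. By (T3),
$$\mathbb E\sup_\Omega|Q_x(g)-\mathbb EQ_x(g)|\le C\,\mathbb E\sup_\Omega|X_x|,$$
where
$$X_x=\sum_{j\in J}g'_j\langle a_j,x\rangle\,(P^\top z(x))_j,\qquad z_i(x)=\langle h_i(g),x\rangle^{p-1}.$$

Condition on $g$. Write $U=U(g)$ and $\beta=\max_i|h_i(g)|$; we may assume $\beta>0$. Put
$$\|y\|_*=\max\Big\{\|y\|_a,\ \max_i|\langle h_i(g),y\rangle|/\beta\Big\}.$$
Using $p\ge4$ again, for $x\in\Omega$ we have
$$|z(x)|\le U^{p/2}\beta^{p/2-1},\qquad|\partial_yz(x)|\le p\,U^{p/2}\beta^{p/2-1}\|y\|_*.$$
Since $\|P\|\le\sqrt3$, the conditional $L_2$ norm of $\partial_yX_x$ is at most $CU^{p/2}\beta^{p/2-1}\|y\|_*$. Apply (T5) conditionally, and then Cauchy–Schwarz:
$$\mathbb EU^p\le CK\lambda^{-p/2}+C\ell^{3/2}(\mathbb EU^p)^{1/2}(\mathbb E\beta^{p-2})^{1/2}.$$

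The $h_i(g)$ are at most $d^p$ centred Gaussian vectors, and $\mathbb E|h_i(g)|^2\le3/\lambda$ by (4). Hence $\mathbb E\beta^{p-2}\le C(\ell/\lambda)^{(p-2)/2}$. Solving the quadratic inequality gives
$$\mathbb EU^p\le C\lambda^{-p/2}\big(K+\lambda\ell^{2+p/2}\big)\le CK(\ell^2/\lambda)^{p/2}.\tag{9}$$

**Step 6: partial colouring.** Consider the set of $\sigma\in W$ satisfying
$$\sup_\Omega|\Lambda_\sigma|\le CK^{1/3}\ell^{3/2},\qquad U(\sigma)\le CK^{1/p}\ell\lambda^{-1/2}.$$
It is closed, symmetric and convex. By (8), (9) and Markov's inequality, its Gaussian measure is at least $1/2\ge e^{-\delta|J|}$.

By (T4), after replacing $\sigma$ by $-\sigma$ if necessary, the set contains a point $\sigma\in[-1,1]^J$ with at least $\delta'N/8$ coordinates equal to $-1$. Then $F_\sigma$ is a sum of at most $(1-\delta'/8)N$ $p$th powers. Since $\ell^2\le\lambda$, (6) gives
$$\sup_\Omega|F_\sigma-F|\le CK^{1/3}\ell^{3/2}+CK\ell^2/\lambda\le CK^{1/3}\ell^2.$$
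This proves the estimate $C\ell^2K^{-2/3}$.

**Step 7: the second estimate.** This estimate is due to [SZ]; we include the short proof. Let $J$ now consist of all short indices, and only reweight them. The map $\sigma\mapsto\sum_j\sigma_ja_j^{\otimes p}$ has squared Hilbert–Schmidt norm at most $|J|$. It therefore has norm at most $\delta^{-1/2}$ on a subspace of codimension at most $\delta|J|$.

For a standard Gaussian $g$ in that subspace, the net bound from §2 gives $\mathbb E\|\sum g_ja_j^{\otimes p}\|_\vee\le C\sqrt d$. Applying (T4) as in Step 6 gives additive error $C\sqrt d$ on $\Omega$. ∎

## 5. The lower bound in Theorem 2

Put $q=p/2$, $D=\lfloor d/p\rfloor$, $\tau=(\log D)/D$ and
$$\rho=\max\{\varepsilon,\tau\},\qquad N=N_p(d,\varepsilon)\le d^p.$$
We may assume that $D$ is large, since the claims are trivial for bounded $d$.

We construct energies for which the vectors in (1) must lie, on average, within $O(\sqrt\rho)$ of a fixed set of polynomial size. We then show that too few configurations are available unless $N$ is large.

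### 5.1 A polynomial that detects a finite set

**Lemma 6.** *There are $n\asymp D^q$ unit vectors $v_s\in\mathbb R^D$ satisfying Lemma 3(b) and (c), and a number $\Phi_*\in[1,2]$, with the following property. Put $\mathcal V=\{\pm v_s\}$ and $\Phi(u)=\sum_s\langle v_s,u\rangle^p$. For every $s$ and every unit vector $u$,*
$$\Phi(u)\le2,\qquad\Phi(v_s)\ge\Phi_*-C\tau,\qquad\Phi(u)\le\Phi_*+C\tau-\tfrac14\operatorname{dist}(u,\mathcal V)^2.$$

*Proof.* Take the random vectors of Lemma 3, with a small $\kappa=\kappa(p)\le1/8$ chosen below. Put
$$\Phi_s=\Phi-\langle v_s,\cdot\rangle^p,\qquad\kappa_0=(n-1)\mathbb E\langle v_1,v_2\rangle^p,\qquad\Phi_*=1+\kappa_0.$$
Conditionally on $v_s$, the mean of $\Phi_s(v_s)$ is $\kappa_0$. By symmetry, the mean of $\nabla\Phi_s(v_s)$ is $p\kappa_0v_s$.

Both $\Phi_s(v_s)$ and each coordinate of $\nabla\Phi_s(v_s)$ are sums of $n-1$ conditionally independent terms with second moment $O(D^{-p})$. Each term is bounded by $p$. By Hoeffding's inequality, each is at most $C\tau^q$ in absolute value except with probability $D^{-3p}$. Truncate at this level and apply Bernstein's inequality. With probability $1-o(1)$, all these sums are within
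$$C\big(\sqrt{nD^{-p}\log D}+\tau^q\log D\big)\le C\sqrt{\log D}/D$$
of their means. We may therefore assume that, for every $s$,
$$|\Phi_s(v_s)-\kappa_0|\le C\tau,\qquad|\nabla\Phi_s(v_s)-p\kappa_0v_s|\le C\sqrt\tau.\tag{10}$$
This gives the second claim.

Let $u$ be a unit vector. After changing its sign, its nearest point in $\mathcal V$ is some $v_s$. Put $\Delta=|u-v_s|$ and $z=\langle u,v_s\rangle=1-\Delta^2/2\ge0$. By Lemma 3(c), any $R$ of the vectors have Gram matrix $\mathrm{Id}+o(1)$. Lemma 3(a) therefore gives
$$\Phi(u)\le(1+o(1))z^{p-2}+\kappa\le z^2+2\kappa.\tag{11}$$
This proves the first claim. It also gives $\Phi_s(v_s)\le2\kappa$, and hence $\Phi_*\le2$.

If $\Delta^2\ge8\kappa$, then (11) gives $\Phi(u)\le1-\Delta^2/4$, as required.

If $\Delta^2<8\kappa$, expand around $v_s$ and use Hölder's inequality:
$$\Phi_s(u)\le\Phi_s(v_s)+\langle\nabla\Phi_s(v_s),u-v_s\rangle+\sum_{t=2}^p\binom pt(2\kappa)^{1-t/p}(2\Delta^p)^{t/p}.$$
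The last sum is at most $C\sqrt\kappa\,\Delta^2$, with $C$ independent of $\kappa$. Choose $\kappa$ so that it is at most $\Delta^2/8$. By (10) and $\langle v_s,u-v_s\rangle\le0$, the linear term is at most $C\sqrt\tau\,\Delta\le\Delta^2/8+C\tau$. Adding $z^p\le1-\Delta^2/2$ completes the proof. ∎

Fix these vectors for the rest of the paper.

### 5.2 Rounding an arbitrary embedding

Call a probability measure $\mu$ on $\mathcal V^p\subset(\mathbb R^D)^p$ *spread* if each of its $p$ marginals gives mass at most $10/n$ to each pair $\{\pm v_s\}$. Put
$$T_\mu=\int a^1\otimes\dots\otimes a^p\,d\mu(a^1,\dots,a^p).$$

**Lemma 7.** *There is a set $\mathcal T$ of at most $D^{CN}$ tensors such that every spread $\mu$ has a decomposition*
$$T_\mu=T+E_1+E_2,\qquad T\in\mathcal T,\quad\|E_1\|_\vee\le C\varepsilon/n,\quad\|E_2\|_\wedge\le C\sqrt\rho.\tag{12}$$

*Proof.* Let $F$ be the energy of $\mu$ on $(\mathbb R^D)^p$. Take $b_1,\dots,b_N$ satisfying (1), and write
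$$b_j=w_j^{1/p}(u_j^1,\dots,u_j^p),\qquad\sum_{i=1}^p|u_j^i|^2=p.$$
Put $T'=\sum_jw_ju_j^1\otimes\dots\otimes u_j^p$.

For unit vectors $x_1,\dots,x_p$, the marginal bounds and Lemma 6 give $F(x_1,\dots,x_p)\le C/n$. For independent signs $\xi_i$,
$$\mathbb E\,\xi_1\cdots\xi_p\Big(\sum_i\xi_it_i\Big)^p=p!\,t_1\cdots t_p.$$
Applying (1) at the points $(\xi_1x_1,\dots,\xi_px_p)$ therefore gives $\|T_\mu-T'\|_\vee\le C\varepsilon/n$.

Average (1) over a standard Gaussian vector in the whole space, and then over one supported in block $i$. This gives
$$\Big|\sum_jw_j-1\Big|\le\varepsilon,\qquad\Big|\sum_jw_j|u_j^i|^p-1\Big|\le\varepsilon.\tag{13}$$
For $t\ge0$ and an integer $q\ge2$, we have $t^q-1-q(t-1)\ge(t-1)^2$. Apply this with $t=|u_j^i|^2$ and sum over $i$. The linear terms cancel, so (13) gives
$$\sum_jw_j\sum_i(|u_j^i|^2-1)^2\le2p\varepsilon.\tag{14}$$

Next sum (1) over the $n$ test vectors $v_s$ placed in block $i$. By Lemma 6,
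$$\sum_jw_j\Phi(u_j^i)\ge(1-\varepsilon)(\Phi_*-C\tau).$$
The last inequality of Lemma 6 and (13) then give
$$\sum_jw_j|u_j^i|^p\operatorname{dist}\big(u_j^i/|u_j^i|,\mathcal V\big)^2\le C\rho,\tag{15}$$
where terms with $u_j^i=0$ are read as zero. Use (14) when $|u_j^i|<1/2$, and both (14) and (15) otherwise. We obtain
$$\sum_jw_j\sum_i\operatorname{dist}(u_j^i,\mathcal V)^2\le C\rho.$$

Replace each $u_j^i$ by a nearest point of $\mathcal V$. By telescoping the tensor products and Cauchy–Schwarz, this changes $T'$ by at most $C\sqrt\rho$ in projective norm. Round each $w_j$ down to a multiple of $1/(ND)$, at a further cost of at most $1/D$. The number of possible results is at most $\big((2ND+1)(2n)^p\big)^N\le D^{CN}$. ∎

### 5.3 A random tensor

Fix $\eta\in[1/\log D,\,1/4]$ and put
$$J=\Big\lfloor\min\{\sqrt\rho/\varepsilon,\ D^{q-1-\eta}\}\Big\rfloor,\qquad L=nJ.$$
Both entries of the minimum are at least $\rho^{-1/2}\ge1$. Hence
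$$J\ge\tfrac12\rho^{-1/2},\qquad J\varepsilon\le\sqrt\rho.\tag{16}$$

Let $1\le m\le s_0$. Independently for $f=1,\dots,L$, make the following independent choices:

- points $a_f^1,\dots,a_f^{p-1}$, independent and uniform in $\mathcal V$;
- points $y_{f,1},\dots,y_{f,m}\in\mathcal V$, obtained by sampling $m$ of the $v_s$ without replacement and giving them independent uniform signs.

Put
$$a_f^p=\frac1{\sqrt m}\sum_{t=1}^my_{f,t},\qquad Y=\sum_{f=1}^La_f^1\otimes\dots\otimes a_f^p.$$
By Lemma 3(b) and (c), $1/2\le|a_f^p|^2\le2$, and every $a_f^i$ has covariance at most $(C/D)\,\mathrm{Id}$.

**Lemma 8.** *Let $B=C_0\eta^{-2}$, where $C_0$ is a sufficiently large constant.*

*(i) With probability at least $1/20$, we have $\|Y\|_\vee\le B$ and $|Y|^2\ge L/4$, and $Y/(L\sqrt m)$ has a decomposition of the form (12).*

*(ii) Suppose $2048B^2m<s_0$. For every fixed tensor $Y'$ with $\|Y'\|_\vee\le B$,*
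$$\mathbb P\big(\langle Y,Y'\rangle\ge L/8\big)\le D^{-cLm/B^3}.$$

*Proof of (i).*

*The injective norm.* We separate heavy and light terms, following Kahn and Szemerédi [FKS]. For each $s$, let
$$A_s=\sum_{f:\,a_f^1=\pm v_s}\zeta_f\zeta_f^\top,\qquad\zeta_f=a_f^2\otimes\dots\otimes a_f^q.$$
Define $A_s'$ in the same way from $a_f^{q+1}$ and $a_f^{q+2}\otimes\dots\otimes a_f^p$. Note that $q+1<p$.

These matrices are sums of $L$ independent positive semidefinite matrices of norm at most $2$. Their means have norm at most $J(C/D)^{q-1}\le CD^{-\eta}$. Take $G=C_2/\eta$ with $C_2$ large. By (T1), each norm exceeds $G$ with probability at most $D^{q-1-C_2/2}$. Thus all $2n$ norms are at most $G$ with probability $1-o(1)$.

For unit vectors $x_1,\dots,x_p$, put $t_f=\prod_i\langle a_f^i,x_i\rangle$. On the event just described, Lemma 3(c) shows that every set $E$ of at most $s_0$ indices satisfies
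$$\sum_{f\in E}\prod_{i\le q}\langle a_f^i,x_i\rangle^2\le2G.$$
The same holds for the product over $i>q$. By Cauchy–Schwarz, $\sum_{f\in E}|t_f|\le2G$. Consequently fewer than $s_0$ terms satisfy $|t_f|>b:=2G/s_0$, and these terms contribute at most $2G$.

For fixed $x_1,\dots,x_p$, and without conditioning, the variables $t_f\mathbf 1_{\{|t_f|\le b\}}$ are independent and symmetric. Their total variance is at most $L(C/D)^p\le CD^{-1-\eta}$, and $b\ge1/D$. By (T2), for large $C_3$ their sum exceeds $C_3G/\eta$ in absolute value with probability at most
$$2(D^{-\eta})^{C_3s_0/(2\eta)}\le2e^{-cC_3D}.$$
A union bound over the product of nets gives $\|Y\|_\vee\le C_0\eta^{-2}$ with probability $1-o(1)$.

*The Euclidean norm.* Condition on everything except the signs of the $a_f^1$. Then $Y$ is a Rademacher sum in a Hilbert space, with $\mathbb E|Y|^2\ge L/2$ and $\mathbb E|Y|^4\le3(\mathbb E|Y|^2)^2$. The Paley–Zygmund inequality gives $\mathbb P(|Y|^2\ge L/4)\ge1/12$.

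*The decomposition.* Let $\mu_0$ be the empirical measure of the $Lm$ rows $(a_f^1,\dots,a_f^{p-1},y_{f,t})$. Then $T_{\mu_0}=Y/(L\sqrt m)$.

Call a row *overloaded* if, in some block, its entry belongs to a pair $\{\pm v_s\}$ of marginal mass greater than $9/n$. Given a row and a block, the number of other indices $f$ using the same pair is binomial. Its mean is at most $J$ in the first $p-1$ blocks and at most $Jm$ in the last. Overloading requires this number to exceed $8J$ or $8Jm$, respectively. By Chebyshev's inequality, each row is overloaded with probability at most $p/J$.

With probability at least $0.99$, the overloaded rows therefore have total mass at most $100p/J$, which is at most $C\sqrt\rho$ by (16). Redistribute their mass uniformly over $\mathcal V^p$. This gives a spread measure $\mu$ with $\|T_\mu-T_{\mu_0}\|_\wedge\le C\sqrt\rho$. Lemma 7 gives the required decomposition, with a larger constant.

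Since $1/12-0.01-o(1)\ge1/20$, part (i) follows.

*Proof of (ii).* Condition on all $a_f^i$ with $i<p$. Then
$$\langle Y,Y'\rangle=\sum_f\langle z_f,a_f^p\rangle$$
for fixed vectors $z_f$ with $|z_f|\le B$. The terms are independent and at most $2B$. If their sum is at least $L/8$, then at least $L'=\lceil L/(32B)\rceil$ of them are at least $1/16$.

Fix $f$, and let
$$S=\{s:|\langle z_f,v_s\rangle|\ge1/(32\sqrt m)\}.$$
Lemma 3(c) gives $\min\{|S|,s_0\}\le2048B^2m<s_0$, so $|S|<s_0$.

The sampled indices outside $S$ contribute at most $1/32$ to $\langle z_f,a_f^p\rangle$. If $j$ sampled indices lie in $S$, they contribute at most $B\sqrt{2j/m}$. Thus $\langle z_f,a_f^p\rangle\ge1/16$ requires
$$j\ge k:=\lceil m/(2048B^2)\rceil.$$
This has probability at most
$$\binom mk(s_0/n)^k\le(CB^2/D)^k\le D^{-k/2},$$
because $n\ge cD^2$ and $B\le C_0\log^2D$. Therefore
$$\mathbb P\big(\langle Y,Y'\rangle\ge L/8\big)\le\binom L{L'}D^{-kL'/2}\le\big(32eB\,D^{-k/2}\big)^{L'}\le D^{-kL'/4}.$$
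Since $kL'\ge cLm/B^3$, part (ii) follows. ∎

### 5.4 Completion of the proof

We claim that
$$N\ge\frac{c\,nJ}{B^5\rho}.\tag{17}$$
Choose $m=\lfloor c_1/(B^2\rho)\rfloor$, with $c_1$ a small constant. Since $\rho\ge\tau$, we have $2048B^2m<s_0$.

Suppose first that $m\ge1$. By Lemma 8(i) and the pigeonhole principle, there is an event $\mathcal E$ of probability at least $1/(20|\mathcal T|)$ on which the conclusions of (i) hold with one fixed $T\in\mathcal T$. Fix a value $Y'$ taken by $Y$ on $\mathcal E$.

On $\mathcal E$, subtract the two decompositions and pair with $Y$. Using $\|Y\|_\wedge\le\sqrt2\,nJ$, $\|Y\|_\vee\le B$ and (16), we get
$$|\langle Y,Y-Y'\rangle|\le CL\sqrt m\,\big(J\varepsilon+B\sqrt\rho\big)\le CLB\sqrt{m\rho}\le L/8,$$
provided $c_1$ is small enough. Since $|Y|^2\ge L/4$, it follows that $\langle Y,Y'\rangle\ge L/8$ on $\mathcal E$. Lemma 8(ii) gives
$$\tfrac1{20}D^{-CN}\le\mathbb P(\mathcal E)\le D^{-cLm/B^3}.$$
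Thus $N\ge cLm/B^3$, which proves (17).

Suppose instead that $m=0$. Then $\rho>c_1/B^2>\tau$ for large $D$. Hence $\rho=\varepsilon$ and $J\le CB$, so (17) follows from the classical bound $N\ge cd^{p/2}$. To recall its proof, apply (1) to $F(x)=|x|^p$. Testing at $x=b_j$ gives $|b_j|^p\le3/2$, while Gaussian averaging gives $\sum_j|b_j|^p\ge cd^{p/2}$.

It remains to choose $\eta$.

If $\varepsilon\ge(\log d)/d$, then $\rho\asymp\varepsilon$. Take $\eta=1/4$. By (16) and (17),
$$N\ge cn\rho^{-3/2}\ge c\,d^{p/2}\varepsilon^{-3/2}.$$

If $\varepsilon<(\log d)/d$, then $\rho\asymp(\log d)/d$. Take $\eta=1/\log D$, so that $D^{-\eta}=1/e$ and $B\le C\log^2d$. Now (17) gives
$$N\ge\frac{c\,d^{p/2}}{\log^{10}d}\min\Big\{\frac1\varepsilon\sqrt{\frac d{\log d}},\ \frac{d^{p/2}}{\log d}\Big\}\ge\frac{c\,\mathcal M}{\log^{11}d}.$$
This completes the proof of Theorem 2. ∎
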